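\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\newcommand{\A}{\mathfrak A}\newcommand{\B}{\mathfrak B}\newcommand{\M}{\mathfrak M}
\newcommand{\LL}{\mathscr L}\newcommand{\Lip}{\mathsf L}\newcommand{\JS}{\mathcal Z}
\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\sa}[1]{\mathfrak{sa}(#1)}
\newcommand{\Mdim}{\operatorname{Mdim}}\newcommand{\Tr}{\operatorname{Tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{The Least Dimension of a Quantum Compact Metric Space}
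\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To understand which C*-algebras carry a finite dimensional geometry, we prove a noncommutative form of the Pontryagin-Schnirelmann theorem. Every unital, stably finite C*-algebra covered by the Elliott classification has a dense *-subalgebra of Gelfand-Kirillov dimension at most two, and a metric spectral triple of spectral and metric dimension at most two. Conversely, these are the only unital simple C*-algebras in the UCT class with a Leibniz Lip-norm of finite metric dimension. The least Gelfand-Kirillov dimension is $0$, $1$ or $2$, and we determine which. The least metric dimension equals the nuclear dimension when $K_0$ is torsion free, and also for all separable unital subhomogeneous C*-algebras.

\medskip\noindent\textsc{R\'esum\'e:} Parmi les C*-alg\`ebres simples, unif\`eres et s\'eparables satisfaisant l'UCT, celles qui admettent une m\'etrique quantique de dimension finie sont exactement les alg\`ebres classifiables stablement finies. La dimension deux suffit toujours.
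\end{abstract}
\maketitle

\section{Introduction}

Noncommutative metric geometry seeks to bring the methods of metric geometry to bear on C*-algebras. Its objects, Rieffel's quantum compact metric spaces \cite{Rieffel}, grew out of Connes' observation that a Dirac operator defines a distance between states \cite{Connes89}. Latr\'emoli\`ere's dual Gromov-Hausdorff propinquity \cite{Lat} makes the Leibniz ones into a complete metric space, in which distance zero remembers the C*-algebra. For this program to inform C*-algebra theory, one must know how the metric and the algebra constrain each other. We take up this question for the most basic invariant, dimension.

The model is classical. A compact metrizable space has metrics of many different box dimensions, but by the theorem of Pontryagin and Schnirelmann \cite{PS} their infimum is the covering dimension. This statement has two halves: a small metric forces topological regularity, and a regular space can be given a small metric. Both notions of dimension have noncommutative versions. Kerr \cite{Kerr} defined the metric dimension of a Lip-norm, showed that it extends box dimension, and computed it for UHF algebras and quantum tori. Covering dimension became the nuclear dimension of Winter and Zacharias \cite{WZ}. For unital simple separable infinite dimensional C*-algebras, finite nuclear dimension amounts to nuclearity and absorption of the Jiang-Su algebra $\JS$ \cite{Winter12,CETWW}. Under the Universal Coefficient Theorem (UCT), it yields classification by K-theory and traces \cite{TWW}.

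An older, algebraic notion of dimension is the growth of a dense subalgebra. Voiculescu \cite{Voi}, following Connes, obtained finitely summable spectral triples from polynomial growth, and Kirchberg and Vaillant \cite{KV} proved that subexponential growth implies nuclearity. Finer regularity has been derived from polynomial growth in the presence of a group or a groupoid \cite{EGM,Nar,AB}. In the other direction, Christensen and Ivan built finitely summable metric spectral triples on AF algebras and on compact metric spaces of finite box dimension \cite{CI1,CI2}.

We write $\mu(\A)$ for the infimum of the metric dimensions of Lip-norms on $\A$ obeying the Leibniz rule, and $\gamma(\A)$ for the infimum of the Gelfand-Kirillov dimensions of dense *-subalgebras. Our main result, Theorem (\ref{main-thm}), concerns a unital simple separable infinite dimensional C*-algebra $\A$ satisfying the UCT. Each of $\mu(\A)$ and $\gamma(\A)$ is finite exactly when $\A$ is nuclear, $\JS$-stable and stably finite, and then:
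\[
\mu(\A)\leq\gamma(\A)=\begin{cases}0&\text{if $\A$ is AF,}\\ 1&\text{if $\A$ is not AF and $K_0(\A)$ is torsion free,}\\ 2&\text{if $K_0(\A)$ has torsion.}\end{cases}
\]
In the first two cases, $\mu(\A)=\gamma(\A)$ is the nuclear dimension. The upper bound is realized by a spectral triple. Thus every simple quantum torus, with any number of generators, can be metrized as a quantum curve, and no stably finite classifiable algebra needs more than the dimension of a surface. For subhomogeneous algebras, $\mu$ and $\gamma$ always equal the nuclear dimension.

The central construction is that of the small subalgebra. It is known that the algebras above are inductive limits of subhomogeneous algebras of dimension at most two \cite{Elliott,TWW}. This alone gives no bound on growth, since the connecting maps can carry a curve onto a set of arbitrarily high dimension. We perturb the generators at every stage of the limit while keeping them on fixed semialgebraic sets of matrices, so that their polynomial relations survive. The use of cell structures is close to \cite{ENST}.

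For the converse we need neither a group nor the UCT. We prove a comparison theorem by a matching argument. It borrows the entropy method for random walks \cite{KaV}, augmenting paths as in \cite{LN}, and the smoothing by almost central density operators which goes back to \cite{Connes76}. The passage from comparison to $\JS$-stability follows Matui and Sato \cite{MS,KR} and the recent solution of the Toms-Winter conjecture \cite{OAI,Regular}.

We leave two questions open. We do not determine the exact value of $\mu(\A)\leq2$ when $K_0(\A)$ has torsion, and we do not bound the nuclear dimension of a general non-simple algebra by its metric dimension.

After fixing definitions, we construct quantum metrics of small dimension and then establish the matching lower bounds. The next two sections prove the converse. We conclude with the main theorem, and with a consequence for limits in the dual propinquity.

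\section{Metric Dimension and Growth}

\begin{notation}
Representations and connecting maps are unital. We write $\sa\A$ for the self-adjoint part of $\A$, $\precsim$ for Cuntz subequivalence, and $d_\tau(a)=\lim\tau(a^{1/n})$ for a tracial state $\tau$. The Hilbert-Schmidt norm is $\|\cdot\|_2$. The \emph{topological dimension} of a separable subhomogeneous C*-algebra is the largest covering dimension of the spaces $\mathrm{Prim}_n$ of its $n$-dimensional irreducible representations. It equals the nuclear dimension \cite{Winter04,WZ}.
\end{notation}

\begin{definition}[\cite{Rieffel,Lat}]
A \emph{Leibniz Lip-norm} on a unital C*-algebra $\A$ is a lower semi-continuous seminorm $\Lip:\sa\A\to[0,\infty]$ with dense domain and kernel $\R1$, whose unit ball is totally bounded modulo $\R1$, and such that:
\[
\max\left\{\Lip\left(\tfrac{ab+ba}2\right),\Lip\left(\tfrac{ab-ba}{2i}\right)\right\}\leq\|a\|\Lip(b)+\Lip(a)\|b\|.
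\]
We call $\Lip$ \emph{fully Leibniz} if it extends to a lower semi-continuous, *-invariant seminorm on $\A$ with $\Lip(ab)\leq\|a\|\Lip(b)+\Lip(a)\|b\|$. A spectral triple is \emph{metric} when $\Lip_D(a)=\|[D,a]\|$ is a Lip-norm, which is then fully Leibniz.
\end{definition}

\begin{definition}[\cite{Kerr}]
Let $N_\Lip(\eps)$ be the least dimension of a subspace of $\A$ which comes within $\eps$ of every $a\in\sa\A$ with $\Lip(a)\leq1$. The \emph{metric dimension} of $\Lip$ is:
\[
\Mdim(\Lip)=\limsup_{\eps\to0}\frac{\log N_\Lip(\eps)}{\log(1/\eps)}.
\]
We denote by $\mu(\A)$ its infimum over all fully Leibniz Lip-norms on $\A$.
\end{definition}

\begin{definition}
An algebra has \emph{Gelfand-Kirillov dimension} at most $d$ if, for each finite subset, the words of length at most $n$ span a space of dimension at most $n^{d+o(1)}$. We denote by $\gamma(\A)$ the infimum of this dimension over the dense unital *-subalgebras of $\A$.
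\end{definition}

\begin{lemma}\label{calculus-lemma}
Let $\Lip$ be a Leibniz Lip-norm on $\A$, and let $\LL$ be the complex span of its domain. Set:
\[
|a|=\|a\|+\sup_{\theta\in\R}\left(\Lip(\Re(e^{i\theta}a))+\Lip(\Im(e^{i\theta}a))\right).
\]
Then $\LL$ is a dense *-subalgebra, complete for $|\cdot|$, and:
\begin{enumerate}
\item $|a_1\cdots a_n|\leq8n^3\max_j|a_j|$ for contractions $a_j\in\LL$,
\item $|f(h)|\leq C\|f\|_{C^5[-1,1]}(1+|h|)$ for self-adjoint contractions $h\in\LL$ and smooth $f$, with $C$ an absolute constant,
\item $|f(h)|\leq C_{f,k}(1+|h|)$ for self-adjoint contractions $h\in M_k(\LL)$ and smooth $f$, where $|h|=\max|h_{il}|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Completeness follows from lower semi-continuity. Expanding into real and imaginary parts gives $|ab|\leq4(\|a\||b|+|a|\|b\|)$, and repeated halving of the product gives (1). By the power series, $|e^{ih}|\leq C(1+|h|)$, so $|e^{inh}|\leq C|n|^3(1+|h|)$ for $n\neq0$. We obtain (2) by extending $f$ periodically and summing its Fourier series. The same proof gives (3), with $4k$ in place of $4$.
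\end{proof}

\section{Quantum Metrics of Small Dimension}

We fix an integer $d\geq0$, and begin with the algebraic part of the construction. We refer to \cite{BCR} for semialgebraic sets.

\begin{definition}
A \emph{$g$-model} $\mathcal P$ is a sequence of compact semialgebraic sets $P_k\subseteq\sa{M_k}^g$ of dimension at most $d$, all but finitely many of them empty. A $g$-tuple of matrices \emph{follows} $\mathcal P$ if it is unitarily conjugate to a direct sum of points of the sets $P_k$. A tuple in a unital subhomogeneous C*-algebra follows $\mathcal P$ if its image in every finite dimensional representation does.
\end{definition}

It suffices to test irreducible representations. The property is preserved by unital *-morphisms between subhomogeneous algebras. A tuple which follows $\mathcal P$ satisfies the \emph{relations of $\mathcal P$}, by which we mean the noncommutative polynomials vanishing on every $P_k$.

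\begin{lemma}\label{growth-lemma}
If a $g$-tuple in a unital algebra satisfies the relations of a $g$-model, then its words of length at most $n$ span a space of dimension $O(n^d)$.
\end{lemma}

\begin{proof}
This span is a quotient of the space of restrictions to $\coprod P_k$ of the noncommutative polynomials of degree at most $n$. The entries of these restrictions are ordinary polynomials of degree at most $n$. The Zariski closure of $P_k$ has dimension at most $d$ \cite[Section 2.8]{BCR}, so its Hilbert function is $O(n^d)$.
\end{proof}

The next lemma adds one generator without destroying the relations of the earlier ones.

\begin{lemma}\label{perturbation-lemma}
Let $\B$ be a separable unital subhomogeneous C*-algebra of topological dimension at most $d$. Let $a_1,\ldots,a_g\in\B$ be self-adjoint contractions such that $(a_1,\ldots,a_i)$ follows an $i$-model $\mathcal P^i$ for each $i<g$. For every $\eps>0$, there exist a $g$-model $\mathcal P^g$ and self-adjoint contractions $a_i'$ with $\|a_i-a_i'\|<\eps$, such that $(a_1',\ldots,a_i')$ follows $\mathcal P^i$ for each $i\leq g$.
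\end{lemma}

\begin{proof}
By \cite[Theorem 2.16]{Phillips}, $\B$ is obtained from the zero algebra by finitely many pullbacks:
\begin{equation}\label{pullback-eq}
\B=\{(b,f)\in\B'\oplus C(X,M_n):\phi(b)=f|_{X_0}\},
\end{equation}
where $X$ is compact metrizable with $\dim X\leq d$, the subset $X_0$ is closed, and $\phi:\B'\to C(X_0,M_n)$ is a unital *-morphism. We argue by induction on the number of pullbacks. Write our tuple as $(b,f)$, and measure tuples by the maximum of the norms.

Let $E\subseteq\sa{M_n}^g$ consist of the tuples of contractions whose first $i$ entries follow $\mathcal P^i$ for each $i<g$. Then $f(X)\subseteq E$. The set $E$ is compact, and it is semialgebraic by the Tarski-Seidenberg theorem. It is therefore triangulable, so there is a retraction $r$ of a neighborhood of $E$ onto $E$. Choose $\delta\in(0,\eps)$ such that $r(y)$ is defined and $\|r(y)-x\|<\eps/2$ whenever $x\in E$ and $\|y-x\|\leq\delta$.

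By induction, we can move $b$ by less than $\delta$ to a tuple $b'$ which keeps the models $\mathcal P^i$, $i<g$, and follows a $g$-model $\mathcal Q$. Let $S$ be the compact semialgebraic set of points of $E$ which follow $\mathcal Q$. Then $\phi(b')$ maps $X_0$ into $S$. Extend $\phi(b')-f|_{X_0}$ to a map $h$ on $X$ of norm at most $\delta$, and set $f'=r\circ(f+h)$. The map $f':X\to E$ extends $\phi(b')$ and is within $\eps/2$ of $f$.

Triangulate $E$ semialgebraically, with $S$ as a subcomplex \cite[Theorem 9.2.1]{BCR}, and subdivide until all simplices have diameter less than $\eps/2$. Consider the simplices $\Delta\not\subseteq S$ of dimension greater than $d$, in order of decreasing dimension. Since $\dim X\leq d$, the restriction $f'^{-1}(\partial\Delta)\to\partial\Delta$ extends to a map $f'^{-1}(\Delta)\to\partial\Delta$ \cite[Chapter VI]{HW}. Replace $f'$ on $f'^{-1}(\Delta)$ by this extension. The result is continuous: no simplex of $S$ has $\Delta$ as a face, and the interiors of the other simplices of higher dimension are already avoided.

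At the end we have a map $f''$ into the union of $S$ and the $d$-skeleton of $E$. It agrees with $f'$ on $X_0$, and each value has stayed in its original closed simplex. Let $\mathcal P^g$ be $\mathcal Q$ with this $d$-skeleton added in size $n$. Every irreducible representation of $\B$ factors through $\B'$ or is an evaluation at a point of $X$, so $(b',f'')$ is the required tuple.
\end{proof}

\begin{theorem}\label{GK-thm}
An inductive limit $\A$ of separable unital subhomogeneous C*-algebras $\B_l$ of topological dimension at most $d$ has a dense unital *-subalgebra of Gelfand-Kirillov dimension at most $d$.
\end{theorem}

\begin{proof}
Choose $l_1<l_2<\cdots$ and self-adjoint contractions $b_g\in\B_{l_g}$ whose images are dense in the unit ball of $\sa\A$. At step $g$, send the $(g-1)$-tuple obtained so far into $\B_{l_g}$, append $b_g$, and apply Lemma (\ref{perturbation-lemma}) with $\eps=2^{-g}$. The $g$-th entries converge in $\A$ to an element $a_g$ within $2^{1-g}$ of the image of $b_g$. Hence the $a_g$ generate a dense *-subalgebra. The model $\mathcal P^g$ never changes after step $g$, and its relations pass to norm limits. Lemma (\ref{growth-lemma}) thus applies to $(a_1,\ldots,a_g)$ for every $g$.
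\end{proof}

We now turn growth into geometry, with no loss in the exponent.

\begin{theorem}\label{triple-thm}
If a separable unital C*-algebra $\A$ has a dense unital *-subalgebra of Gelfand-Kirillov dimension at most $d\in[0,\infty)$, then $\A$ has a metric spectral triple which is $p$-summable for all $p>d$ and satisfies $\Mdim(\Lip_D)\leq d$. In particular, $\mu(\A)\leq\gamma(\A)$.
\end{theorem}

\begin{proof}
We may assume that the subalgebra $\mathscr B$ has countably many self-adjoint generators. Give them positive integer degrees, and let $V_n$ be the span of the words of degree at most $n$. If the degrees increase fast enough, then $\dim V_n\leq n^{d+o(1)}$.

Take an Auerbach basis of $V_n$ and extend its dual functionals to $\A$. Each is dominated in modulus by $y\mapsto\psi(y^*y)^{1/2}$ for some state $\psi$. Averaging these states, and then summing over $n$ with weights proportional to $n^{-2}$, we obtain a state $\varphi$ with:
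\[
\|y\|\leq C(1+n)^{d+2}\varphi(y^*y)^{1/2}\qquad(y\in V_n).
\]
Let $(\pi,H)$ be its GNS representation. Choose an orthonormal basis $e_0=1,e_1,\ldots$ of $H$ in $\mathscr B$, with degrees $n_i$, such that $\{e_i:n_i\leq n\}$ is a basis of $V_n$. Let $\A$ act faithfully on a separable Hilbert space $K_0$. For $0<\eps\leq1/2$, define $\tilde v:H\otimes K_0\to K_0$ by $\tilde v(e_i\otimes\zeta)=e^{-\eps n_i}e_i\zeta$. Then:
\[
R=\tilde v\tilde v^*=\sum_ie^{-2\eps n_i}e_ie_i^*\in\A,\qquad1\leq R\leq\eps^{-C},
\]
and $v=R^{-1/2}\tilde v$ is a co-isometry. We claim that for self-adjoint $a\in\mathscr B$:
\begin{equation}\label{intertwine-eq}
\|av-v(\pi(a)\otimes1)\|\leq C_a\,\eps\log(1/\eps).
\end{equation}

Indeed, if $a\in V_w$, then $\pi(a)=\sum_{|l|\leq w}\pi(a)_l$, where $\pi(a)_l$ raises degrees by $l$ and has norm at most $\|a\|$. We have $a\tilde v=\tilde v(T\otimes1)$ with $T=\sum e^{\eps l}\pi(a)_l$, and $\|T-\pi(a)\|\leq C_a\eps$. Set $b=R^{-1/2}aR^{1/2}$. Then $bv=v(T\otimes1)$, so $b=v(T\otimes1)v^*$ and $\|b-b^*\|\leq2C_a\eps$. Let $\Delta$ be the commutator with $-\frac12\log R$, so that $b=e^\Delta a$ and $b^*=e^{-\Delta}a$. Then $b-a=F(\Delta)(b-b^*)$, where:
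\[
F(x)=\frac1{1+e^{-x}}=\frac12+\int_0^\infty\frac{\sin(xt)}{\sinh(\pi t)}\,dt.
\]
Since $e^{it\Delta}$ is isometric, $\|\sin(t\Delta)\|\leq t\|\Delta\|\leq Ct\log(1/\eps)$. Thus $\|b-a\|\leq C_a\eps\log(1/\eps)$, which proves (\ref{intertwine-eq}).

For $j\geq1$, let $v_j$ and $R_j$ correspond to $\eps=2^{-j}$, and set $\lambda_j=2^j/j$. Set also $\lambda_0=1$ and $v_0(e_i\otimes\zeta)=\delta_{i0}\zeta$. On $K=K_0\oplus(H\otimes K_0)$, consider the representation $\rho=\mathrm{id}\oplus(\pi\otimes1)$ and the operators $T_j=\lambda_j(v_j+v_j^*)$. Decompose $\rho$ into cyclic representations with vectors $\zeta_1,\zeta_2,\ldots$, and let $N$ act as $n+2^l$ on $V_n\zeta_l\ominus V_{n-1}\zeta_l$. For $a\in\mathscr B$, the operator $\rho(a)$ has finite band width, so $[N,\rho(a)]$ is bounded. Let $\A$ act diagonally on $\bigoplus_{j\geq0}(K\oplus K)$, and set:
\[
D=\bigoplus_{j\geq0}\begin{pmatrix}N+2^{j+1}&T_j\\T_j&-N-2^{j+1}\end{pmatrix}.
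\]
By (\ref{intertwine-eq}), $D$ has bounded commutators with $\mathscr B$. Since $\|T_j\|\leq2^j$, the min-max principle shows that $|D|$ has $O((\log\lambda)^2\dim V_{\lceil2\lambda\rceil})$ eigenvalues below $\lambda$. This gives the summability.

Let $a\in\sa\A$ with $\Lip_D(a)\leq1$. The off-diagonal corners of $[D,a]$ give:
\[
\|a-v_j(\pi(a)\otimes1)v_j^*\|\leq1/\lambda_j\qquad(j\geq0).
\]
For $j=0$ this reads $\|a-\varphi(a)\|\leq1$. So the kernel of $\Lip_D$ consists of scalars, and we may assume $\|a\|\leq1$. For large $j$, the restriction of $v_j$ to degrees above $j^22^j$ has norm at most $2^{-j}$. Hence $a$ is within $(j+2)2^{-j}$ of the subspace $R_j^{-1/2}V_{2j^22^j}R_j^{-1/2}$, whose dimension is at most $2^{j(d+o(1))}$. This proves both total boundedness and the bound on $\Mdim(\Lip_D)$.
\end{proof}

\section{Lower Bounds}

As in \cite{Kerr}, our lower bounds come from orthogonal unitaries.

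\begin{lemma}\label{orthogonal-lemma}
Let $\Lip$ be a fully Leibniz Lip-norm on $\A$. Then $\Mdim(\Lip)\geq k$ under either of the following assumptions:
\begin{enumerate}
\item there are unitaries $u_1,\ldots,u_k\in\LL$ such that the products $u_1^{n_1}\cdots u_k^{n_k}$ are orthonormal for some state,
\item there are self-adjoint $h_1,\ldots,h_k\in\LL$ such that the values of the characters of $C^*(1,h_1,\ldots,h_k)$ on this tuple fill a cube of $\R^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
In Case (1), the $n^k$ products with $1\leq n_j\leq n$ have Lip-norm at most $Cn$. So they lie within $1/2$ of a subspace of dimension $N_\Lip(1/(4Cn))$. By Bessel's inequality, this dimension is at least $\frac34n^k$. In Case (2), let $s$ be the side of the cube. An average of characters gives a state under which $(h_j)$ is uniformly distributed on the cube. Extend it to $\A$ and apply (1) to $u_j=e^{2\pi ih_j/s}$.
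\end{proof}

\begin{theorem}\label{subhomogeneous-thm}
The real rank of a separable unital C*-algebra $\A$ is at most $\mu(\A)$. If $\A$ is subhomogeneous, then $\mu(\A)=\gamma(\A)=\dim_{\mathrm{nuc}}(\A)$, and both infima are attained.
\end{theorem}

\begin{proof}
Fix a fully Leibniz Lip-norm. If the real rank is at least $k\geq1$, then $\sum h_j^2$ fails to be invertible on a nonempty open set of self-adjoint $k$-tuples. Choose such a tuple in $\LL$. For every small $\lambda\in\R^k$, some state vanishes on $\sum(h_j-\lambda_j)^2$. It restricts to a character with values $\lambda$, so Lemma (\ref{orthogonal-lemma}) applies.

Next suppose that $\dim\mathrm{Prim}_n(\A)\geq k$. By local triviality and the countable sum theorem, a subquotient of $\A$ is $C(X,M_n)$ for a compact $X$ with $\dim X\geq k$. Being unital, it is a quotient of $\A$. By smooth functional calculus, some self-adjoint $p\in\LL$ maps to a rank one projection $\bar p$. For self-adjoint $a\in\LL$, the image of $pap$ is $f\bar p$, and these functions $f$ are dense in $C(X,\R)$. Some map $X\to\R^k$ has a stable value \cite[Chapter VI]{HW}, so the range of every nearby map contains a cube. Lemma (\ref{orthogonal-lemma}) applies to suitable $h_j=pa_jp$. Thus $\mu(\A)$ is at least the topological dimension. Theorems (\ref{GK-thm}) and (\ref{triple-thm}) give the reverse inequalities.
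\end{proof}

\begin{proposition}\label{gap-prop}
Let $\A$ be a separable unital C*-algebra. Then $\gamma(\A)<1$ if and only if $\A$ is AF. Moreover, $\gamma(\A)<2$ if and only if $\A$ is an inductive limit of separable unital subhomogeneous algebras of topological dimension at most $1$, and in this case $K_0(\A)$ is torsion free.
\end{proposition}

\begin{proof}
The ``if'' statements follow from Theorem (\ref{GK-thm}). Conversely, $\A$ is the closure of an increasing sequence of finitely generated *-subalgebras of the given dense subalgebra. If their dimension is less than $1$, they are finite dimensional. If it is less than $2$, then it is at most $1$ by Bergman's gap theorem \cite{KL}, so they satisfy polynomial identities \cite{SSW}. Their closures are then subhomogeneous, and have topological dimension at most $1$ by Theorem (\ref{subhomogeneous-thm}).

Consider a pullback (\ref{pullback-eq}) with $\dim X\leq1$. The restriction $K^1(X)\to K^1(X_0)$ is onto, and $K^0(X)=C(X,\mathbb Z)$. By the Mayer-Vietoris sequence, $K_0(\B)$ embeds in $K_0(\B')\oplus C(X,\mathbb Z)$. Induction and continuity of $K_0$ finish the proof.
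\end{proof}

\section{Comparison}

We now study what finite metric dimension forces on the algebra. Here the Lip-norm need not be fully Leibniz. We use only the following assumption, which holds for some $d$ whenever $\Mdim(\Lip)<\infty$.

\begin{hypothesis}\label{dimension-hyp}
$\Lip$ is a Leibniz Lip-norm on $\A$, and $d\geq1$. For every representation of $\A$, unit vector $\xi$ and $r\geq2$, there is a projection $Q$ of rank at most $r^d$ such that $\|(1-Q)a\xi\|\leq|a|/r$ for all $a\in\LL$.
\end{hypothesis}

\begin{lemma}\label{entropy-lemma}
Assume Hypothesis (\ref{dimension-hyp}). Let $\mathcal U_1,\ldots,\mathcal U_n$ be sets of at most $c$ unitaries $u\in\LL$ with $|u|\leq M$, each containing $1$. Let $\rho_0$ be a rank one projection in a representation of $\A$, and let $\rho_j$ be the average of $u\rho_{j-1}u^*$ over $u\in\mathcal U_j$. Then for some $j\in\{1,\ldots,n\}$:
\[
\|[u,\rho_{j-1}^{1/2}]\|_2\leq C_d\left(c\log(2nM)/n\right)^{1/4}\qquad(u\in\mathcal U_j).
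\]
\end{lemma}

\begin{proof}
Let $B=8n^3M$. The decreasing eigenvalues $\lambda_i$ of $\rho_n$ satisfy $\sum_{i>r^d}\lambda_i\leq B^2/r^2$ for $r\geq2$, whence $\sum\lambda_ii^{1/d}\leq2B$. By the inequalities of Gibbs and Jensen, the von Neumann entropy satisfies:
\[
S(\rho_n)\leq\sum\lambda_i\log(2i^2)\leq\log2+2d\log(2B).
\]
Choose $j$ with $S(\rho_j)-S(\rho_{j-1})\leq S(\rho_n)/n$. This increment is the average over $\mathcal U_j$ of the relative entropies $S(u\rho_{j-1}u^*\|\rho_j)$. The inequalities of Powers-St\o rmer and Pinsker give $\|\rho^{1/2}-\rho'^{1/2}\|_2^4\leq2S(\rho\|\rho')$. We apply this to $u$ and to $1$, and use the triangle inequality.
\end{proof}

The next proposition extends the theorem of \cite{KV}, where the growth is exact rather than approximate.

\begin{proposition}\label{nuclear-prop}
Under Hypothesis (\ref{dimension-hyp}), $\A$ is nuclear and every nonzero quotient of $\A$ has a tracial state.
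\end{proposition}

\begin{proof}
Apply Lemma (\ref{entropy-lemma}) in a representation of the quotient, with all $\mathcal U_j$ equal. We get states which are almost invariant under any given finite set of unitaries of $\LL$. These unitaries span $\LL$, so a cluster point is a trace.

For nuclearity, it suffices to show that every factor $\M$ generated by $\A$ on a separable Hilbert space is injective. Suppose it is not. There is a conditional expectation, not necessarily normal, from $\M$ onto a semifinite non-injective subalgebra $\mathfrak N$. Indeed, take $\mathfrak N=\M$ if $\M$ is semifinite. Otherwise write $\M\cong\mathfrak N\rtimes\R$ by Takesaki duality, and average the dual action with an invariant mean. By the Connes-Haagerup criterion \cite[Lemma 2.2]{Haa}, there are a finite projection $p\in\mathfrak N$ and unitaries $u_1,\ldots,u_k$ of $p\mathfrak Np$ with:
\[
\theta=\Big\|\frac1k\sum u_i\otimes\bar u_i\Big\|<1.
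\]
A trace of $p\mathfrak Np$, composed with the expectation, is a state of $p\M p$ invariant under conjugation by the $u_i$.

Let $\eps\in(0,1)$ and set $b_i=Ju_iJ$ in the standard form of $\M$. Day's convexity argument and the Powers-St\o rmer inequality give a unit vector $\xi$ with $\|u_ib_i\xi-\xi\|<\eps$. By Kaplansky's theorem, the same inequality holds with contractions $a_i\in\LL$ in place of the $u_i$. Let $T=\frac1k\sum a_ib_i$. Then $\langle(T^*T)^n\xi,\xi\rangle\geq(1-\eps)^{2n}$. We can write $(T^*T)^n$ as an average $\E\,a_wb_w$ over words of length $2n$, with $|a_w|\leq Cn^3$.

Take $Q$ from Hypothesis (\ref{dimension-hyp}) with $r=2Cn^3(1-\eps)^{-2n}$. The map $Z\mapsto\frac1k\sum b_iZb_i^*$ has norm $\theta$ on Hilbert-Schmidt operators, so $\E\|Qb_w^*\xi\|^2\leq\|Q\|_2\theta^{2n}$. Therefore:
\[
\tfrac12(1-\eps)^{2n}\leq\E|\langle Qa_w\xi,b_w^*\xi\rangle|\leq r^{d/4}\theta^n.
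\]
Taking $n$-th roots gives $(1-\eps)^{2+d/2}\leq\theta$, which is false for small $\eps$.
\end{proof}

Our next lemma turns a fractional matching between two projections into a single operator. What matters is that the exponent $\alpha$ does not depend on the number of terms. For a self-adjoint Hilbert-Schmidt operator $\sigma$, write $\partial a=[a,\sigma]$ and $\ell(a)=\|\partial a\|_2$. This seminorm is *-invariant and Leibniz, and $\ell(f(a))\leq\mathrm{Lip}(f)\ell(a)$ for self-adjoint $a$.

\begin{lemma}\label{matching-lemma}
There are absolute constants $C,\alpha>0$ with the following property. Let $\|\sigma\|_2\leq1$, let $p,q$ be orthogonal projections in a von Neumann algebra $\mathfrak N$ on the same Hilbert space, and let $x_1,\ldots,x_k\in q\mathfrak Np$ and $0<\delta\leq1$ satisfy:
\[
\sum x_i^*x_i=p,\qquad\sum x_ix_i^*\leq\tfrac14,\qquad\ell(p)^2+\sum\ell(x_i)^2\leq\delta^2.
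\]
Then some unitary $U\in1+(p+q)\mathfrak N(p+q)$ satisfies $\ell(U)+\|pUp\sigma\|_2\leq C\delta^\alpha$.
\end{lemma}

\begin{proof}
We describe a random improvement of any unitary $U$ of this form. Set:
\[
e=pUp,\qquad x=(1-p)Up,\qquad f=1-xx^*,\qquad t=(2-x^*x)^{1/2}x^*,
\]
and $\Lambda=\delta+\ell(U)$. Then $e^*e+x^*x=p$, $t=pt$ and $t^*t+f^2=1$. The seminorm $\ell$ is at most $C\Lambda$ on $e$, $f$ and $t$.

For nonempty words $w$ in the letters $1,\ldots,k$, define $z_i=x_i$ and $z_{iw}=x_itz_w$. By induction, $\sum_{|w|=j}z_wz_w^*\leq4^{-j}$. The map $Z\mapsto(fZ,x_1tZ,\ldots,x_ktZ)$ is an isometry, so for every $j\geq1$:
\begin{equation}\label{stopping-eq}
\sum_{|w|<j}z_w^*f^2z_w+\sum_{|w|=j}z_w^*z_w=p.
\end{equation}
Let $\Lambda_j^2=\sum_{|w|<j}\|f\partial z_w\|_2^2+\sum_{|w|=j}\|\partial z_w\|_2^2$. We have $\partial z_{iw}=x_it\,\partial z_w+\partial(x_it)z_w$, and:
\[
\sum_i\sum_{|w|=j}\|\partial(x_it)z_w\|_2^2\leq4^{-j}(\delta+\ell(t))^2.
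\]
The same isometry and Minkowski's inequality give $\Lambda_{j+1}\leq\Lambda_j+C2^{-j}\Lambda$. Thus $\Lambda_j\leq C\Lambda$ for all $j$. Fix $J\geq2$ with $2^{-J}\leq\delta$. From the Leibniz rule and the identity $z_we\sigma=z_w\partial e+(\partial z_w)e+\sigma z_we$, we get:
\begin{equation}\label{remainder-eq}
\sum_{|w|<J}\ell(fz_w)^2\leq C\Lambda^2,\qquad\sum_{|w|=J}\|z_we\sigma\|_2^2\leq C\Lambda^2.
\end{equation}

Let $Y=\sum_{|w|<J}\varsigma_wfz_w\in q\mathfrak Np$, where the $\varsigma_w$ are independent uniform fourth roots of unity. Then $\E\,Y^*Y\leq p$ and $\E\,YY^*\leq f^2/3$. Counting pairings gives $\E(Y^*Y)^2\leq4/3$. Set $W=\exp(Y-Y^*)$ and $U'=WU$, so that:
\[
e'=pU'p=\cos(|Y|)\,e+(pWq)x,
\]
where here $|Y|=(Y^*Y)^{1/2}$. The operator $pWq$ is odd in $Y$, and $(pWq)^*(pWq)\leq YY^*$. The cross terms in $\E\,e'^*e'$ thus vanish by symmetry. Using $\cos^2u\leq1-u^2+u^4/3$, the inequality $x^*f^2x\leq e^*e$, and (\ref{stopping-eq}), we obtain:
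\[
\E\,e'^*e'\leq\left(\tfrac49+\tfrac13\right)e^*e+\sum_{|w|=J}e^*z_w^*z_we.
\]
Since $\ell(W)\leq2\ell(Y)$, the estimates (\ref{remainder-eq}) give an absolute constant $C_0\geq2$ with:
\[
\E(\delta+\ell(U'))^2\leq C_0\Lambda^2,\qquad\E\|e'\sigma\|_2^2\leq\tfrac79\|e\sigma\|_2^2+C_0\Lambda^2.
\]
Start from $U=1$ and iterate $j$ times. The expectation of $\ell(U)^2+\|pUp\sigma\|_2^2$ is then at most $(7/9)^j+3C_0^j\delta^2$. We conclude by taking $j=\lfloor\log(1/\delta)/\log C_0\rfloor$.
\end{proof}

We group the data for the comparison theorem.

\begin{hypothesis}\label{data-hyp}
Assume Hypothesis (\ref{dimension-hyp}). Let $0<t<1$ and $K=\lceil16/t\rceil$. Let $x_1,\ldots,x_k\in\A$ with $b=\sum x_ix_i^*\leq1$, and set $\eta=t/(8k)$. The positive contraction $G^0=(x_i^*x_l)\in M_k(\A)$ is Cuntz equivalent to $b$. Fix a positive contraction $G\in M_k(\LL)$ with $\|G-G^0\|<\eta/2$, and set $s=\sum G_{ii}$. Let $f_0$ be a smooth function of $s$ with values in $[0,1]$, equal to $0$ below $3t/4$ and to $1$ above $t$.
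\end{hypothesis}

\begin{lemma}\label{state-lemma}
Assume Hypothesis (\ref{data-hyp}). There are $\beta,B>0$, depending only on $d$, such that for all large $n$ and every state $\psi$ of $\A$, some positive contraction $h\in\LL$ satisfies:
\[
h\precsim b\otimes1_K,\qquad|h|\leq n^B,\qquad\psi(f_0(1-h)f_0)\leq n^{-\beta}.
\]
\end{lemma}

\begin{proof}
Constants $C$ may depend on the data, but not on $n$ or $\psi$. If $\psi(f_0^2)=0$, take $h=0$. Otherwise, let $\zeta$ be the normalization of the vector $f_0$ in the GNS space of $\psi$.

\emph{An almost central vector.} For $1\leq j\leq n^{10}$, choose smooth functions $f_j$ of $s$ with values in $[0,1]$, vanishing below $t/2$, such that $f_jf_{j-1}=f_{j-1}$ and $|f_j|\leq Cn^{50}$. This is possible by Lemma (\ref{calculus-lemma}). Let $G_j=(f_jG_{il}f_j)$. Let $\mathcal U_j$ consist of $1$ and the unitaries $(1-y^2/4)^{1/2}+iy/2$, where $y$ runs over the real and imaginary parts of the entries of $G_j$.

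Lemma (\ref{entropy-lemma}), started at $\zeta$, gives an index $j$ such that $\xi=\rho_{j-1}^{1/2}$ satisfies $\|u\xi-\xi u\|_2\leq Cn^{-2}$ for $u\in\mathcal U_j$. We view $\xi$ as a unit vector in the Hilbert space $\mathscr H$ of Hilbert-Schmidt operators. Let $\M$ be the von Neumann algebra generated by the left action of $\A$ on $\mathscr H$. It commutes with the right action. Since $f_j\zeta=\zeta$, and $f_j(u-1)=u-1$ for $u\in\mathcal U_i$ with $i<j$, we have $f_j\xi=\xi$. So the projection $p=1_{[t/2,\infty)}(f_jsf_j)\in\M$ fixes $\xi$.

Apply Lemma (\ref{entropy-lemma}) again, on $\mathscr H$, starting at $\xi$ and using $n$ copies of $\mathcal U_j$. We obtain a finite list $\mathcal W$ of words of length at most $n$ in $\mathcal U_j$, and a positive operator $\sigma$ on $\mathscr H$, with:
\[
\sigma^2=\kappa\sum_{w\in\mathcal W}|w\xi\rangle\langle w\xi|,\qquad\kappa=1/\#\mathcal W,\qquad\ell(u)\leq Cn^{-1/5}\quad(u\in\mathcal U_j).
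\]
Each word satisfies $\|w\xi-\xi w\|\leq C/n$. Hence for any contractive column $y$ over $\M$:
\begin{equation}\label{transfer-eq}
\big|\,\|y\sigma\|_2-\|y\xi\|\,\big|\leq C/n.
\end{equation}
In particular, $\|(1-p)\sigma\|_2\leq C/n$ and $\ell(p)\leq C/n$.

\emph{The matching.} Let $\phi:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,\eta]$ and to $1$ on $[2\eta,1]$. Set $H=\phi(G_j)$. As $H^2\geq G_j-2\eta$, we have $p\sum_i(H^2)_{ii}\,p\geq tp/4$. Let $r$ be the inverse square root of this element in $p\M p$. The columns $c_i=(H_{li}r)_l$ satisfy $\sum c_i^*c_i=p$ and $\sum c_ic_i^*\leq4/t$. Their ranges lie under $q=1_{[\eta,1]}(G_j)$, and $\ell\leq Cn^{-1/5}$ on their entries.

In $M_{1+kK}(\M)$, place $p$ in the first diagonal entry and $K$ copies of $q$ in the remaining diagonal blocks. Map $p$ into each copy by each of the columns $K^{-1/2}c_i$. Lemma (\ref{matching-lemma}) applies to this family and to the normalization of $\sigma\otimes1$. The part of $Up$ below its first entry is a contractive column $y=(y_l)\in\M^{kK}$. With $\alpha'=\min(\alpha,1)/5$, and using (\ref{transfer-eq}):
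\[
(q\otimes1_K)y=y,\qquad\ell(y_l)\leq Cn^{-\alpha'},\qquad\|y\xi\|\geq1-Cn^{-\alpha'}.
\]

\emph{Return to $\LL$.} Define $V:\ell^2(\mathcal W)\to\mathscr H$ by $V\delta_w=\sqrt\kappa\,w\xi$, with polar decomposition $V=\sigma J$. Hypothesis (\ref{dimension-hyp}) gives a projection $Q$ of rank at most $(Cn^{54})^d$ with $\|(1-Q)\sigma\|_2\leq1/n$. Let $v=(\sqrt\kappa\,w)_{w\in\mathcal W}$, a contractive row over $\LL$. Set:
\[
X_l=J^*Qy_lJ,\qquad y_l'=vX_lv^*\in\LL.
\]
The column $y'$ is contractive, and $|y_l'|\leq\|X_l\|_2\max|w'w^*|\leq Cn^{B'}$, where $B'$ depends only on $d$. Moreover, $\|y_lV-VX_l\|_2\leq\ell(y_l)+1/n$. Let $(a_w)$ be the contractive row $vX_l$, so that $a_w\xi=VX_l\delta_w$. Then:
\[
y_l'\xi=\sqrt\kappa\sum a_ww^*\xi\approx\sqrt\kappa\sum a_w\xi w^*\approx\kappa\sum y_lw\xi w^*\approx y_l\xi.
\]
The three errors are at most $C/n$, $\|y_lV-VX_l\|_2$ and $C/n$. Thus $\|y'\xi-y\xi\|\leq Cn^{-\alpha'}$.

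Let $g:[0,1]\to[0,1]$ be smooth, equal to $0$ on $[0,\eta/2]$ and to $1$ on $[\eta,1]$. Set $h'=y'^*(g(G_j)^2\otimes1_K)y'$. Since $g(G_j)\precsim(G_j-\eta/2)_+\precsim G^0$, we have $h'\precsim b\otimes1_K$. Also $\langle h'\xi,\xi\rangle\geq1-Cn^{-\alpha'}$. This number is an average of numbers $\langle w^*h'w\zeta,\zeta\rangle$, where $w$ runs over the words of the first walk. We take $h=w^*h'w$ for the best $w$. Lemma (\ref{calculus-lemma}) bounds $|h|$ by $C$ times a power of $n$ depending only on $d$. For large $n$, the constants are absorbed by adjusting the exponents.
\end{proof}

\begin{definition}
A unital C*-algebra has \emph{property (C)} if for every $t>0$ there is an integer $m(t)$ such that, for all finite families with $\sum x_ix_i^*\leq1$:
\[
\Big(\sum x_i^*x_i-t\Big)_+\precsim\Big(\sum x_ix_i^*\Big)\otimes1_{m(t)}.
\]
\end{definition}

\begin{theorem}\label{comparison-thm}
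Under Hypothesis (\ref{dimension-hyp}), $\A$ has property (C).
\end{theorem}

\begin{proof}
Assume Hypothesis (\ref{data-hyp}). By Lemma (\ref{state-lemma}) and the Hahn-Banach theorem, a convex combination of the elements $f_0(1-h)f_0$ has norm at most $2n^{-\beta}$. Take $R=\lfloor n^{\beta/5}\rfloor$ with $n$ large. We get a finitely valued random positive contraction $e=f_0(1-h)f_0$ with:
\[
h\precsim b\otimes1_K,\qquad\|\E\,e\|\leq R^{-4},\qquad|e|\leq R^{B_1},
\]
where $B_1$ depends only on $d$. Fix an integer $m>d(B_1+3)$. We claim that, for large $R$, some $m$ values of $e$ make $\sum_{i=1}^m(1-e_i)$ invertible.

If not, any $m$ values have a common fixed unit vector in the universal representation. Take independent samples $e_1,\ldots,e_R$. For each $m$-element subset $I$ of the indices, choose such a vector $\xi_I$ depending only on $(e_i)_{i\in I}$. For $j\notin I$, independence gives $\E\|e_j\xi_I\|^2\leq R^{-4}$. So we can fix a sample for which $\sum_{j\notin I}\|e_j\xi_I\|^2\leq R^{-3}$ on average over $I$.

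For signs $\varsigma\in\{\pm1\}^R$, let $u_\varsigma$ be the ordered product of the contractions $1-2e_j$ over the indices with $\varsigma_j=-1$. Let $\varsigma_I=\prod_{i\in I}\varsigma_i$. By telescoping, $\|u_\varsigma\xi_I-\varsigma_I\xi_I\|\leq2\sum_{j\notin I}\|e_j\xi_I\|$. In a direct sum of representations, set:
\[
\xi=\tbinom Rm^{-1/2}\bigoplus_I\xi_I,\qquad\xi_\varsigma=\tbinom Rm^{-1/2}\bigoplus_I\varsigma_I\xi_I.
\]
Then $\|u_\varsigma\xi-\xi_\varsigma\|\leq2/R$ and $|u_\varsigma|\leq24R^{B_1+3}$. Hypothesis (\ref{dimension-hyp}) with $r=96R^{B_1+3}$ gives $Q$ with $\|Q\xi_\varsigma\|\geq1/2$ for all $\varsigma$. Averaging the squares over $\varsigma$ yields $\binom Rm\leq4r^d$. This is false for large $R$, and the claim follows.

Write these values as $e_i=f_0(1-h_i)f_0$, and let $a=(s-t)_+$. As $af_0=a$, we have $a\sum(1-e_i)a=a(\sum h_i)a$. Since $\|s-\sum x_i^*x_i\|<t$, we conclude that:
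\[
\Big(\sum x_i^*x_i-2t\Big)_+\precsim a\precsim\sum h_i\precsim b\otimes1_{mK}.
\]
The integer $mK$ depends only on $d$ and $t$.
\end{proof}

\section{Absorption of the Jiang-Su Algebra}

Property (C) is formally weaker than strict comparison, so we cannot simply quote \cite{OAI,Regular}. We work with the following assumption.

\begin{hypothesis}\label{simple-hyp}
$\B$ is a unital simple separable nuclear infinite dimensional C*-algebra with a tracial state and property (C). We denote by $\B^\omega$ its uniform tracial ultrapower: the quotient of $\ell^\infty(\B)$ by the sequences with $\lim_\omega\sup_\tau\tau(x_n^*x_n)=0$. A \emph{limit trace} is a trace $(x_n)\mapsto\lim_\omega\tau_n(x_n)$ on $\B^\omega$.
\end{hypothesis}

\begin{lemma}\label{real-rank-lemma}
Under Hypothesis (\ref{simple-hyp}), $\B^\omega$ has real rank zero.
\end{lemma}

\begin{proof}
Let $a\in\sa\B$, $\delta>0$ and $a_\pm=(\pm a-\delta)_+$. Let $\mathcal S$ be the nonempty set of $h\in\sa\B$ with $ha_\pm=\pm a_\pm$. Write $k_\tau(h)$ for the trace of the kernel projection of $h$ in the GNS representation of $\tau$, and set $\theta=\inf_{h\in\mathcal S}\sup_\tau k_\tau(h)$. By compactness of the trace space, the supremum over $\tau$ of the spectral mass of $[-\eps,\eps]$ decreases to $\sup_\tau k_\tau(h)$ as $\eps\to0$. Rescaling and truncating, we find for every $\eta>0$ a contraction $h\in\mathcal S$ such that $b=1-h^2$ satisfies $d_\tau(b)\leq\theta+\eta$ for all $\tau$.

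Suppose $\theta>0$, and let $m=m(\theta/8)$. By Glimm's lemma, there is a nonzero $c\geq0$ with $d_\tau(c)\leq\theta/(4m)$ for all $\tau$. By simplicity, there are $r_1,\ldots,r_k\in\overline{\B c}$ with $\sum r_ir_i^*=1$. Choose $h$ and $b$ as above for $\eta=\theta/(16mk)$. The element $s=\sum r_i^*br_i$ satisfies $s\precsim c$, $\|s\|\leq k$ and $\tau(s)=\tau(b)$. Property (C) for the family $b^{1/2}r_i$ lets us write $(s-\theta/4)_+=\sum_{j=1}^my_j^*y_j$ with $g=\sum y_jy_j^*\in\overline{b\B b}$. Thus:
\[
d_\tau(g)\leq\theta/4,\qquad\tau(g)\geq\tau(b)-\theta/4,\qquad\|g\|\leq mk.
\]
Set $h'=h+16g/\theta\in\mathcal S$. If $\tau(b)\leq\theta/2$, then $k_\tau(h')\leq k_\tau(h)+d_\tau(g)\leq3\theta/4$. Otherwise, $P=1_{[\theta/8,\infty)}(g)$ has trace at least $2\eta$, and $Ph'P\geq P$. The projections $P$ and $\ker h'$ then meet trivially, and both lie under the support of $b$. So $k_\tau(h')\leq\theta-\eta$. This contradicts the definition of $\theta$.

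Hence $\theta=0$. Applying this coordinatewise to $a\in\sa{\B^\omega}$ gives a self-adjoint unitary $h$ with $ha_\pm=\pm a_\pm$. The element $a_+-a_-+\delta h$ is invertible and within $2\delta$ of $a$.
\end{proof}

That real rank zero of the tracial ultrapower implies uniform property $\Gamma$ is due to \cite{OAI}. We include a proof.

\begin{lemma}\label{gamma-lemma}
Under Hypothesis (\ref{simple-hyp}), every matrix algebra embeds unitally in $\B^\omega\cap\B'$.
\end{lemma}

\begin{proof}
\emph{Halving.} By \cite{PR}, a unital algebra of real rank zero with no finite dimensional representation contains, unitally, a direct sum of matrix algebras of sizes at least $n$, for any $n$. So $\B^\omega$ has a full projection $f$ of trace at most $1/n$ in every tracial state. For any projection $q$, the same theorem applies to the full corner defined by $q\oplus f$. It splits $q\oplus f$ into two projections $e_1,e_2$ whose traces differ by at most $2/n$. Riesz decomposition \cite{Zhang} gives $q=q_1+q_2$ with $q_i\precsim e_i$. Then $|\tau(q_1-q_2)|\leq3/n$ for all $\tau$.

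Now let $F\subseteq\B^\omega$ be a unital finite dimensional subalgebra, and let $Y\subseteq\B^\omega$ be finite. We claim that some self-adjoint unitary $z\in F'\cap\B^\omega$ makes $\sup_\tau|\tau(zy)|$ as small as we wish for all $y\in Y$. Averaging over the unitaries of $F$, we may assume $Y\subseteq F'\cap\B^\omega$. This algebra is isomorphic to a direct sum of corners of $\B^\omega$, so it has real rank zero. By successive refinement, it has a partition of unity into projections $q$ such that each $qyq$ is close in norm to a multiple of $q$. We halve each $q$ and let $z=\sum(q_1-q_2)$.

\emph{A central element.} Let $Y\subseteq\sa\B$ be finite and let $\eps>0$. In each tracial representation of $\B^\omega$, the algebra $\B$ generates a hyperfinite von Neumann algebra \cite{Connes76}. The algebra $\ell^\infty(\B^\omega)$ has real rank zero and maps onto the tracial ultrapower of $\pi_\tau(\B^\omega)''$, so matrix units lift along this map. Thus, for each $\tau$, some $F$ as above approximates $Y$ in $\|\cdot\|_{2,\tau}$. By the Hahn-Banach theorem, there are $F_1,\ldots,F_n$ and elements $y_j\in F_j$, for $y\in Y$, with $\frac1n\sum_j\|y-y_j\|_{2,\tau}^2<\eps^2/8$ for all $\tau$.

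Choose self-adjoint unitaries $z_j\in F_j'\cap\B^\omega$ successively. We require $z_j$ to be almost orthogonal, in all traces, to the words of length at most $3$ in $Y$ and $z_1,\ldots,z_{j-1}$. Set $S_j=z_1+\cdots+z_j$. Up to arbitrarily small errors, we have $\tau(S_j^4)\leq\tau(S_{j-1}^4)+6(j-1)+1$ and $\|[S_n,y]\|_{2,\tau}^2=\sum_j\|[z_j,y-y_j]\|_{2,\tau}^2$. So $Z=S_n/\sqrt n$ satisfies, for all $y\in Y$ and all $\tau$:
\begin{equation}\label{martingale-eq}
\|[Z,y]\|_{2,\tau}<\eps,\quad|\tau(Zy)|<\eps,\quad|\tau(Z^2y)-\tau(y)|<\eps,\quad\tau(Z^4)<4.
\end{equation}
Passing to a suitable coordinate, we obtain (\ref{martingale-eq}) with $Z\in\sa\B$.

\emph{Uniform distribution.} Let $\lambda>0$ and let $\mathfrak D\subseteq\B^\omega$ be a separable subalgebra. Apply (\ref{martingale-eq}) coordinatewise and exponentiate $i\lambda Z$. By Taylor's formula, we get a unitary $u$ commuting with $\mathfrak D$ such that:
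\[
|\tau(u^ky)-(1-\lambda^2k^2/2)\tau(y)|\leq|\lambda k|^3\|y\|
\]
for all $y\in\mathfrak D$, $k\in\mathbb Z$ and limit traces $\tau$. Starting from $\mathfrak D=\B$, choose $u_1,\ldots,u_N$ in this way, adjoining each to $\mathfrak D$. For $0<|\lambda k|\leq1$ and $y\in\B$, their product $U$ satisfies:
\[
|\tau(U^ky)|\leq\left((1-\lambda^2k^2/2)^N+2|\lambda k|\right)\|y\|.
\]
So for any continuous $f$ on the circle, $\tau(f(U)y)$ is uniformly close to $\tau(y)\int f$ when $\lambda$ is small and $N$ is large. Taking functions with disjoint supports, we obtain uniform property $\Gamma$ \cite[Proposition 2.2]{CETW}. The lemma follows from \cite[Theorem 4.6]{CETW}.
\end{proof}

\begin{theorem}\label{Z-thm}
Assume Hypothesis (\ref{dimension-hyp}). If $\A$ is simple and infinite dimensional, then it is nuclear, stably finite and $\JS$-stable.
\end{theorem}

\begin{proof}
By Proposition (\ref{nuclear-prop}) and Theorem (\ref{comparison-thm}), $\A$ satisfies Hypothesis (\ref{simple-hyp}). It has a faithful trace, so it is stably finite. By Haagerup's theorem, its quasitraces are traces.

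Kirchberg and R\o rdam \cite[Sections 2 and 5]{KR} prove that such an algebra is $\JS$-stable if $M_2$ embeds unitally in $\A^\omega\cap\A'$ and it has \emph{local weak comparison}. The latter means that, for some constant $c$ and all positive $a,b\in\A$, the inequality $c\sup_\tau d_\tau(a)<\inf_\tau d_\tau(b)$ implies $a\precsim b$. By Lemma (\ref{gamma-lemma}), only this remains to be checked. We take $m=m(1/2)$ and $c=2m$.

By compactness, some positive contraction $b_1\in C^*(b)$ has $\inf_\tau\tau(b_1)>2m\sup_\tau d_\tau(a)$. Multiply it by a unital copy of $M_m$ in $\A^\omega\cap\A'$, and lift the resulting order zero map to order zero maps into $\overline{b\A b}$. The image of a minimal projection under a suitable lift is an element $b'$ with $b'\otimes1_m\precsim b$ and $d_\tau(a)<d_\tau(b')$ for all $\tau$.

The algebra $\A\otimes M_{2^\infty}$ has strict comparison \cite{Rordam92}. So for $\eps>0$ there is $k$ with $(a-\eps)_+\otimes1_k\precsim b'\otimes1_k$. Let $a_1$ be a continuous function of $a$ with values in $[0,1]$, equal to $0$ below $2\eps$ and to $1$ above $3\eps$. There is $X\in M_k(\A)$ with $X^*X=a_1\otimes1_k$ and $XX^*\in M_k(\overline{b'\A b'})$. The entries $x_i$ of $k^{-1/2}X$ satisfy $\sum x_i^*x_i=a_1$, and $\sum x_ix_i^*$ is a contraction in $\overline{b'\A b'}$. By property (C):
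\[
(a-3\eps)_+\precsim(a_1-1/2)_+\precsim b'\otimes1_m\precsim b.
\]
As $\eps$ is arbitrary, $a\precsim b$.
\end{proof}

\section{The Least Dimension}

We use the following consequences of classification. A unital simple separable nuclear $\JS$-stable C*-algebra has nuclear dimension $0$ if it is AF, and $1$ otherwise \cite{CETWW}. Under the UCT it is determined by its Elliott invariant \cite{TWW}. If it is also stably finite, it is therefore one of Elliott's models \cite{Elliott}, \cite[Theorem 6.2]{TWW}. These are inductive limits of separable subhomogeneous algebras of topological dimension at most $2$, and at most $1$ when $K_0$ is torsion free. Passing to corners, we may take the inductive system to be unital.

\begin{theorem}\label{main-thm}
Let $\A$ be a unital simple separable infinite dimensional C*-algebra satisfying the UCT. The following assertions are equivalent:
\begin{enumerate}
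\item $\A$ has a Leibniz Lip-norm of finite metric dimension,
\item $\A$ has a dense *-subalgebra of finite Gelfand-Kirillov dimension,
\item $\A$ is nuclear, $\JS$-stable and stably finite,
\item $\A$ has a metric spectral triple which is $p$-summable for all $p>2$, with $\Mdim(\Lip_D)\leq2$.
\end{enumerate}
When they hold, $\gamma(\A)$ is attained, and:
\begin{itemize}
\item if $K_0(\A)$ is torsion free, then $\mu(\A)=\gamma(\A)=\dim_{\mathrm{nuc}}(\A)$, and (4) holds with this number in place of $2$,
\item if $K_0(\A)$ has torsion, then $\mu(\A)\leq\gamma(\A)=2$.
\end{itemize}
\end{theorem}

\begin{proof}
Under (3), Theorem (\ref{GK-thm}) applies with $d=2$, with $d=1$ if $K_0(\A)$ is torsion free, and with $d=0$ if $\A$ is AF. Together with Theorem (\ref{triple-thm}), this gives (2), (4) and all the upper bounds. Assertion (4) implies (1) trivially, and (2) implies (1) by Theorem (\ref{triple-thm}). Assertion (1) implies (3) by Theorem (\ref{Z-thm}). When $K_0(\A)$ has torsion, Proposition (\ref{gap-prop}) gives $\gamma(\A)\geq2$.

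It remains to show that $\A$ is AF if some fully Leibniz Lip-norm has metric dimension less than $1$. By Theorem (\ref{subhomogeneous-thm}), $\A$ has real rank zero. The unitaries of $\LL$ are dense in the unitary group, by polar decomposition and Lemma (\ref{calculus-lemma}). None of them has full spectrum, by Lemma (\ref{orthogonal-lemma}), so the unitary group is connected. The algebra $\A$ has stable rank one and weakly unperforated $K_0$ \cite{Rordam04}. Hence $K_1(\A)=0$, and the torsion free group $K_0(\A)$ is a simple non-cyclic dimension group whose states are the traces of $\A$. This is the Elliott invariant of an infinite dimensional simple AF algebra, and classification concludes the proof.
\end{proof}

\begin{example}
For the Jiang-Su algebra and for every simple quantum torus, $\mu=\gamma=1$. By Lemma (\ref{orthogonal-lemma}), the usual Lip-norms on a quantum $k$-torus have dimension at least $k$. On the other hand, the simple AH algebra of \cite{Toms} is not $\JS$-stable, so each of its Leibniz Lip-norms has infinite metric dimension.
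\end{example}

The completeness theorem of \cite{Lat} produces its limits as abstract quotients. A uniform bound on dimension makes the simple ones recognizable.

\begin{corollary}
Let $(\A_n,\Lip_n)$ be a Cauchy sequence for the dual propinquity, with limit $(\A,\Lip)$. Suppose that $N_{\Lip_n}(\eps)\leq C\eps^{-d}$ for all $n$ and all $\eps\leq1$. Then $\A$ is nuclear. If it is simple and infinite dimensional, it is stably finite and $\JS$-stable. If it also satisfies the UCT, all the assertions of Theorem (\ref{main-thm}) hold.
\end{corollary}

\begin{proof}
Choose journeys from $\A$ to $\A_n$ with lengths tending to $0$. For $a$ in the domain of $\Lip$, pick $a_n$ in the target set of $a$ at level $\Lip(a)$, so that $\Lip_n(a_n)\leq\Lip(a)$. The estimates on target sets in \cite[Section 4]{Lat} show that $a\mapsto(a_n)$ is linear and preserves the Jordan and Lie products modulo null sequences. Applied also to the reversed journeys, they show that it is isometric. It thus extends to a unital embedding of $\A$ in an ultraproduct of the $\A_n$.

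In this ultraproduct, the unit ball of $\Lip$ lies within $\eps$ of a subspace of dimension at most $C\eps^{-d}$. Every representation of $\A$ is a subrepresentation of the restriction of a representation of the ultraproduct. So Hypothesis (\ref{dimension-hyp}) holds, with a larger exponent, and we apply Proposition (\ref{nuclear-prop}) and Theorem (\ref{Z-thm}).
\end{proof}

\end{document}
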